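\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\I}{\mathbf 1}
\newcommand{\dd}{{\mathrm{d}}}
\newcommand{\ii}{{\mathrm{i}}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Zeros of sums of $L$-functions off the critical line]{Zeros of sums of $L$-functions off the critical line: the Bombieri--Hejhal lower bound}
\author{Claude}
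\date{Autonomous unpublished manuscript}

\begin{abstract}
Bombieri and Hejhal conjectured that the number of zeros of a linear combination of distinct $L$-functions which lie off the critical line, up to height $T$, has order $T\log T/\sqrt{\log\log T}$. We prove the lower bound unconditionally, for every polynomial other than a monomial in automorphic $L$-functions of arbitrary degree. The proof combines a local estimate for sums of independent random variables with a way of transferring zeros from truncated Euler products which needs no zero density estimate. Under the Riemann hypothesis for the terms of a linear combination, we also prove the matching upper bound for the zeros at distance more than $a/\log T$ from the line, for any fixed $a>0$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BHNY}, Bourgade, Hughes, Nikeghbali and Yor showed that the logarithm of the characteristic polynomial of a Haar distributed element of $U(N)$ has the law of a sum of $N$ independent random variables. In the model of Keating and Snaith \cite{KS}, where $N$ stands for $\log T$, the logarithm of an $L$-function at height $T$ should therefore behave like a random walk with variance of order $\log\log T$. Two independent walks of this kind end within bounded distance of each other with probability of order $(\log\log T)^{-1/2}$.

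This probability has an arithmetic meaning. Where one term dominates a sum of $L$-functions, the zeros of the sum follow the zeros of that term. Where two terms have comparable size, they are free to leave the critical line. Bombieri and Hejhal \cite{BH} proved, under the Riemann hypothesis and a spacing hypothesis for each term, that almost all zeros of a real linear combination of $L$-functions with a common functional equation lie on the line. They conjectured (see also the account in \cite{LL}) that the number of exceptions up to height $T$ has order
\begin{equation}\label{eq:BH}
\frac{T\log T}{\sqrt{\log\log T}}.
\end{equation}
Our aim is to prove the lower bound in this conjecture, with no unproved hypothesis and in every degree.

Let $L_1,\dots,L_J$ satisfy the following conditions, where $z\cdot z'=\sum_j z_jz_j'$.
\begin{itemize}
\item[(H1)] For $\Re s>3/2$ we have $L_j(s)=\exp\sum_{n\ge2}\lambda_j(n)n^{-s}$, where $\lambda=(\lambda_1,\dots,\lambda_J)$ is supported on prime powers and $|\lambda(n)|\ll n^\theta$ for some $\theta<1/2$.
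\item[(H2)] Each $L_j$ extends holomorphically to $\CC$, except for a possible pole at $1$, and has polynomial growth in vertical strips.
\item[(H3)] There are $c,C>0$ such that, for all unit vectors $z\in\CC^J$ and $2\le y\le y'$,
\[
c\log\frac{\log y'}{\log y}-C\le\sum_{y<n\le y'}\frac{|z\cdot\lambda(n)|^2}{n}\le C\log\frac{\log y'}{\log y}+C.
\]
\end{itemize}
The last condition is a weak form of Selberg's orthogonality. All three hold for distinct, suitably normalized, cuspidal automorphic $L$-functions over $\mathbb Q$ (Section~\ref{sec:automorphic}). Let $P$ be a polynomial with complex coefficients and at least two monomials, and put
\[
F(s)=P(L_1(s),\dots,L_J(s)).
\]
Write $N_F(\sigma,T)$ for the number of zeros $\rho=\beta+\ii\gamma$ of $F$ with $\beta>\sigma$ and $T\le\gamma\le2T$, counted with multiplicity. Our main result, Theorem~\ref{thm:lower}, states that for some $r_0>0$ and all large $T$,
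\begin{equation}\label{eq:main}
N_F(\tfrac12+r,T)\gg\frac{T}{r\sqrt{\log(1/r)}}\qquad\text{uniformly for }\frac1{\log T}\le r\le r_0.
\end{equation}
The choice $r=1/\log T$ gives \eqref{eq:BH}. This applies to the function of Davenport and Heilbronn \cite{DH} and to Epstein zeta functions of imaginary quadratic fields with class number greater than one.

The closest earlier results are due to Hejhal and to Lamzouri and Lee. Hejhal \cite{Hej} found the order of $N_F(\frac12+r,T)$ for almost all linear combinations of two $L$-functions, in the range $(\log\log T)^\kappa/\log T\le r\le(\log T)^{-\delta}$ with $\kappa>1$ and $\delta>0$. For a given linear combination, Lamzouri and Lee \cite{LL} proved an asymptotic formula, with main term of the order appearing in \eqref{eq:main}, when $(\log T)^{-\nu}\le r\le1/\log\log T$ and $\nu$ is small. This produces about $T(\log T)^{\nu}$ zeros off the line. Both works assume a zero density estimate near the critical line, which is known for cuspidal $L$-functions only in degrees one and two. In general degree, the theorem of Booker and Thorne \cite{BT} gives $\gg T$ zeros with $\beta>1$ under the Ramanujan conjecture.

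The paper proceeds as follows. In Section~\ref{sec:blocks} we split the truncated Euler products into blocks and obtain local estimates for their logarithms, keeping all primes up to a fixed power of $T$. In Section~\ref{sec:transfer} we show that a zero of the truncation of $F$ forces $F$ to have zeros. We do not know that the truncation approximates $F$. We prove instead that their logarithmic derivatives are close wherever the Blaschke product formed from the zeros of $F$ has modulus near one. The lower bound is deduced in Section~\ref{sec:lower}. In Section~\ref{sec:upper} we take a real linear combination with a common functional equation, assume the Riemann hypothesis for its terms, and obtain
\[
N_F\Big(\frac12+\frac a{\log T},T\Big)\asymp_a\frac{T\log T}{\sqrt{\log\log T}}\qquad\text{for every fixed }a>0.
\]
We do not prove the conjectured upper bound for $a=0$, which depends on very small gaps between zeros. Under a quantitative spacing hypothesis we obtain it up to a factor $\log\log\log T$.

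Several tools are borrowed. Truncated exponentials over blocks of primes come from Harper \cite{Har} and Radziwi\l\l\ and Soundararajan \cite{RaSo}. Their use, with band-limited functions, to localize a sum over primes is in Arguin, Bourgade and Radziwi\l\l\ \cite{ABR}. Section~\ref{sec:transfer} is inspired by Nevanlinna's use of the logarithmic derivative, and by Selberg's device of absorbing a sum over zeros into the quantity being estimated. For zeros on the line, see the recent work of Lamzouri \cite{Lam}. The analogue for characteristic polynomials of the theorem of Bombieri and Hejhal is proved in \cite{BHNN}.

Throughout, $s=\sigma+\ii t$, $T$ is large, and implied constants may depend on the $L_j$ and on $P$.

\section{Decomposition into independent blocks}\label{sec:blocks}

In this section we estimate the probability that the logarithms of the truncated Euler products take prescribed values. Only (H1) and (H3) are used.

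\subsection{The random model}

Let $K\ge4$ be a constant and $x=T^{1/K}$. Let $w(n)=1$ for $n\le x$, $w(n)=2-\log n/\log x$ for $x<n\le x^2$, and $w(n)=0$ for $n>x^2$. Put
\[
\ell(s)=\sum_nw(n)\lambda(n)n^{-s}\in\CC^J .
\]
We work at a scale $r$, and set
\[
\frac1{\log x}\le r\le r_0,\qquad s_0=\frac12+2r,\qquad V=\log\frac1r .
\]
The constant $r_0$ is taken small in terms of the parameters $\Lambda$ and $\kappa$ introduced below. Implied constants do not depend on $K$, $\Lambda$ or $\kappa$ unless this is indicated.

Let the $X_p$ be independent and uniform on the unit circle, and extend them completely multiplicatively. The symbols $\Prob$, $\E$ and $\|\cdot\|_q$ refer to these variables. A \emph{polynomial of length $N$} is a linear combination of the $X_a\overline{X_b}$ with $ab\le N$. The symbols $\Prob_T$ and $\E_T$ mean that $X_p$ is replaced by $p^{-\ii\tau}$, with $\tau$ uniform on a given interval of length at least $T/2$. Distinct numbers $\log(a/b)$ with $ab\le N$ differ by at least $1/(2N)$. The mean value theorem of Montgomery and Vaughan \cite{MV} therefore gives
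\begin{equation}\label{eq:MV}
\tfrac12\E|A|^2\le\E_T|A|^2\le2\E|A|^2\qquad\text{if $A$ has length at most }\sqrt T.
\end{equation}
If $Y$ is a sum of independent centered vectors, each bounded by $b\ll1$, we shall use the standard bounds
\begin{equation}\label{eq:moments}
\|Y\|_q\ll_q\|Y\|_2+b,\qquad \E e^{u|Y|}\ll\exp(C_u\|Y\|_2^2).
\end{equation}

Let $x_k=x^{2e^{-k}}$, and let $m$ be the least integer with $\log x_m\le r^{-1/2}$, so that $\log x_m\asymp r^{-1/2}$. For $0\le k<m$, block $k$ consists of the primes in $(x_{k+1},x_k]$. We call these primes \emph{large}. Block $m$ consists of the \emph{small} primes $p\le x_m$. Fix a surjective real linear map $\Theta:\CC^J\to\RR^d$, put $a_0=2/(\frac12-\theta)$, and define
\[
Y_k=\Theta\Big(\sum_{p\text{ in block }k}\ \sum_{n=p^a\le x_k^{a_0}}w(n)\lambda(n)X_nn^{-s_0}\Big),\qquad S_h=\sum_{k=h}^mY_k,\qquad S=S_0 .
\]
By (H1), the contribution of each prime $p$ is $O(p^{\theta-1/2})$, and the powers omitted from block $k$ contribute $O(1/x_k)$. Hence, under $\Prob_T$,
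\begin{equation}\label{eq:Sell}
S=\Theta(\ell(s_0+\ii\tau))+O(r).
\end{equation}
For $\xi\in\RR^d$ we can write $\xi\cdot\Theta(z')=\Re(z\cdot z')$ with $|z|\asymp|\xi|$. Thus (H3) gives
\begin{equation}\label{eq:var}
\|Y_k\|_2\ll1\quad(k<m),\qquad \E(\xi\cdot Y_m)^2\asymp\E(\xi\cdot S)^2\asymp V|\xi|^2.
\end{equation}

A \emph{local form} is a sum $U=\sum_{j}\sum_{n\le x^2}c_{j,n}\lambda_j(n)X_nn^{-1/2}$ with
\[
|c_{j,n}|\ll(r'\log n)^{1/4}n^{-r'/2}\qquad\text{for some }r'\in(0,r].
\]
Each prime contributes $O(r^{1/4})$ to such a sum. Write $U=U'+U''$, where $U'$ collects the powers of large primes and $U''$ those of small primes. Applying (H3) on the ranges $e^k<\log n\le e^{k+1}$ gives $\|U\|_2\ll1$ and $\|U''\|_2^2\ll(r\log x_m)^{1/2}$. By \eqref{eq:moments},
\begin{equation}\label{eq:local}
\|U'\|_q\ll_q1,\qquad\|U''\|_q\ll_qr^{1/8}.
\end{equation}

\subsection{Conditioning by a polynomial}

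Fix a smooth even function $\psi_0\ge0$ on $\RR^d$, supported in $|\xi|\le1/2$, with $\int\psi_0^2=1$. For $\Lambda\ge1$ let
\[
\psi(\xi)=\Lambda^{-d/2}\psi_0(\xi/\Lambda),\qquad g(y)=\int\psi(\xi)e^{\ii\xi\cdot y}\,\dd\xi .
\]
The function $g$ is real, and $g(0)=\int\psi\asymp\Lambda^{d/2}$.

\begin{lem}\label{lem:small}
Let $A(\xi)$ be a bounded function of $\xi$ and of the $X_p$ with $p$ large, which vanishes for $|\xi|>\Lambda$. Then
\begin{equation}\label{eq:small}
\E\Big|\int e^{\ii\xi\cdot Y_m}A(\xi)\,\dd\xi\Big|^2\ll V^{-d/2}\int\E|A(\xi)|^2\,\dd\xi .
\end{equation}
Moreover $\E g(S-v)^2\gg V^{-d/2}$ for $|v|\le\sqrt V$.
\end{lem}

\begin{proof}
A centered real variable $Z$ with $|Z|\le1/2$ satisfies $|\E e^{\ii Z}|\le\exp(-\E Z^2/3)$. For $|\xi|\le2\Lambda$, this applies to the contributions to $\xi\cdot Y_m$ of all but $O_\Lambda(1)$ primes. By \eqref{eq:var}, when $r$ is small,
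\[
|\E e^{\ii\xi\cdot S}|\le|\E e^{\ii\xi\cdot Y_m}|\le e^{-cV|\xi|^2}\qquad(|\xi|\le2\Lambda),
\]
with $c>0$ independent of $\Lambda$. To get \eqref{eq:small}, expand the square, use the independence of $Y_m$ and $A$, and bound $2|A(\xi)A(\xi')|$ by $|A(\xi)|^2+|A(\xi')|^2$.

Next,
\[
\E g(S-v)^2=\int(\psi*\psi)(\xi)\,e^{-\ii\xi\cdot v}\,\E e^{\ii\xi\cdot S}\,\dd\xi,\qquad(\psi*\psi)(0)=1.
\]
Replace $\xi$ by $\xi/\sqrt V$. By the central limit theorem and dominated convergence, the integral is $(2\pi)^dV^{-d/2}(\phi(v/\sqrt V)+o(1))$ as $r\to0$. Here $\phi$ is the centered Gaussian density with the covariance of $S/\sqrt V$. By \eqref{eq:var}, $\phi\gg1$ on the unit ball.
\end{proof}

We now replace $g(S_h-v)$ by a polynomial. For a positive integer $D$, let $d_k=2(D+k)$ for $k<m$, and let $d_m=2\lceil V^2\rceil$. With $E_n(z)=\sum_{a<n}z^a/a!$, put
\begin{gather*}
Q_{h,v}=\int\psi(\xi)e^{-\ii\xi\cdot v}\prod_{k=h}^mE_{d_k}(\ii\xi\cdot Y_k)\,\dd\xi,\\
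\eta_k=\frac{(\Lambda|Y_k|)^{d_k}}{(d_k-1)!},\qquad\cE=\prod_{k<m}(1+\eta_k)-1.
\end{gather*}
As the $d_k$ are even, all of these are polynomials. Their length is at most $\prod_kx_k^{a_0d_k}=x^{O(D)}$, because $d_m\log x_m\ll1/r\le\log x$. Taylor's formula gives $|E_{d_k}(\ii\xi\cdot Y_k)-e^{\ii\xi\cdot Y_k}|\le\eta_k$ for $|\xi|\le\Lambda$. Hence, pointwise,
\begin{equation}\label{eq:pointwise}
|Q_{h,v}-g(S_h-v)|\le g(0)\Big(\prod_{k=h}^m(1+\eta_k)-1\Big).
\end{equation}
From $y^n/n!\le e^{-n}e^{ey}$, \eqref{eq:moments} and \eqref{eq:var} we get
\begin{equation}\label{eq:eta}
\|\eta_k\|_q\ll_{q,\Lambda}d_ke^{-d_k}\quad(k<m),\qquad\|\eta_m\|_8\le r .
\end{equation}
By independence, $\|\cE\|_8\le\prod_{k<m}(1+\|\eta_k\|_8)-1$. Given $\kappa\in(0,1]$, we can therefore fix $D=D(\Lambda,\kappa)$ so that $\|\cE\|_8\le\kappa$.

\begin{lem}\label{lem:Q}
Let $W$ be a bounded function of the $X_p$ with $p$ large. For $0\le h\le m$ and $v\in\RR^d$,
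\begin{align}
\|g(S_h-v)W\|_2&\ll V^{-d/4}\|W\|_2,\label{eq:Q1}\\
\|(Q_{h,v}-g(S_h-v))W\|_2&\ll\kappa V^{-d/4}\|W\|_4,\label{eq:Q2}\\
\|Q_{h,v}\|_4&\ll\Lambda^{d/2}.\label{eq:Q3}
\end{align}
If $|v|\le\sqrt V$, then also
\begin{equation}\label{eq:Q4}
\|(S-v)Q_{0,v}\|_2\ll\Lambda^{-1}V^{-d/4}.
\end{equation}
\end{lem}

\begin{proof}
The bound \eqref{eq:Q1} is a case of \eqref{eq:small}, and \eqref{eq:Q3} follows from \eqref{eq:pointwise}. Let $N(\xi)=\prod_{h\le k<m}E_{d_k}(\ii\xi\cdot Y_k)$ and
\[
Q^\flat=\int\psi(\xi)e^{\ii\xi\cdot(Y_m-v)}N(\xi)\,\dd\xi .
\]
Then $|Q_{h,v}-Q^\flat|\le g(0)\eta_m(1+\cE)$, and so $\|Q_{h,v}-Q^\flat\|_4\ll\Lambda^{d/2}r$. Since $r=e^{-V}$ and $\|S\|_4\ll\sqrt V$, it is enough to prove \eqref{eq:Q2} and \eqref{eq:Q4} for $Q^\flat$. The first follows from \eqref{eq:small} and the inequality $|N(\xi)-e^{\ii\xi\cdot(S_h-Y_m)}|\le\cE$.

For the second take $h=0$. As $E_n'(z)=E_n(z)-z^{n-1}/(n-1)!$, we have
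\[
|\nabla N-\ii(S-Y_m)N|\le\Lambda^{-1}(1+\cE)\sum_{k<m}\eta_k\le\Lambda^{-1}(1+\cE)^2
\]
on the support of $\psi$. An integration by parts gives
\[
(S-v)Q^\flat=\ii\int e^{\ii\xi\cdot(Y_m-v)}\Big(N\nabla\psi+\psi\big(\nabla N-\ii(S-Y_m)N\big)\Big)\dd\xi .
\]
Since $|N|\le1+\cE$ and $\int|\nabla\psi|^2\ll\Lambda^{-2}$, we conclude by \eqref{eq:small}.
\end{proof}

\subsection{Two local estimates}

Let $\dd\varpi(y)=r\,\dd y/(\pi(r^2+y^2))$ be the Cauchy law of scale $r$. In the next statement it is essential that $R$ does not depend on $\varepsilon$.

\begin{prop}\label{prop:lower}
Let $\ee\in\RR^J$ be nonzero. There is $R\ge1$ such that, for every $\varepsilon>0$, one can choose $K$ and $r_0$ with the following property. If $1/\log x\le r\le r_0$, $v\in\CC^J$ and $|v|\le\sqrt V$, then with $\Prob_T$-probability $\gg_{\ee,\varepsilon}V^{-J}$ the point $z=s_0+\ii\tau$ satisfies
\begin{gather}
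|\ell(z)-v|\le\varepsilon,\qquad r|\ee\cdot\ell'(z)|\ge1/R,\label{eq:ev1}\\
\int\Big(|\ell(z-r+\ii y)-\ell(z)|+r|\ell'(z-r+\ii y)|\Big)\dd\varpi(y)\le R.\label{eq:ev2}
\end{gather}
\end{prop}

\begin{proof}
Take for $\Theta$ the identification of $\CC^J$ with $\RR^{2J}$, and let $Q=Q_{0,v}$. If $\kappa$ is small enough, the two lemmas and \eqref{eq:local} give
\[
\|Q\|_2\asymp V^{-J/2},\qquad\|QU^2\|_2\ll V^{-J/2},\qquad\|Q(\cE+\eta_m)\|_2\ll\kappa V^{-J/2}
\]
for every local form $U$.

Let $U_0$ be the local form corresponding to $r\,\ee\cdot\ell'(z)$. Applying (H3) to the range $c/r<\log n\le1/r$, with $c$ small, shows that $\|U_0\|_2\gg1$. The Berry--Esseen inequality then gives $\Prob(|U_0'|\le b)\ll b+r^{1/4}$. By \eqref{eq:Q1}, if $b$ is a small constant, this event carries at most half of $\E g(S-v)^2$. Hence $\|g(S-v)U_0'\|_2\gg V^{-J/2}$. By \eqref{eq:Q2}, \eqref{eq:Q3} and \eqref{eq:local}, it follows that $\|QU_0\|_2\gg V^{-J/2}$ for small $\kappa$.

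Let $\Prob^*$ be the probability measure with density proportional to $|Q|^2$ with respect to $\Prob_T$. If $K$ is large in terms of $D$, we may apply \eqref{eq:MV} to the polynomials above and to \eqref{eq:Q4}. This gives
\[
\E^*|U_0|^2\gg1,\qquad\E^*|U|^4\ll1,\qquad\E^*|S-v|^2\ll\Lambda^{-2},\qquad\E^*(\cE+\eta_m)^2\ll\kappa^2 .
\]
By the Paley--Zygmund inequality, $\Prob^*(|U_0|\ge c_0)\ge c_0$ for some $c_0>0$ independent of $\Lambda$ and $\kappa$.

The coordinates of $r\ell'(z-r+\ii y)$ and of $(1+|y|/r)^{-1/4}(\ell(z-r+\ii y)-\ell(z))$ are local forms, uniformly in $y$. The integral in \eqref{eq:ev2} therefore has bounded mean under $\Prob^*$. Choose $R\ge1/c_0$ so that \eqref{eq:ev2} fails with $\Prob^*$-probability at most $c_0/4$. Choose $\kappa$ so that the same is true of $\cE+\eta_m\le1$. Given $\varepsilon$, choose $\Lambda$ so that the same is true of $|S-v|\le\varepsilon/2$.

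In view of \eqref{eq:Sell}, the conditions \eqref{eq:ev1}, \eqref{eq:ev2} and $\cE+\eta_m\le1$ hold together with $\Prob^*$-probability at least $c_0/4$. On that event $|Q|\le4g(0)$ by \eqref{eq:pointwise}. Its $\Prob_T$-probability is thus $\gg_\Lambda\E_T|Q|^2\gg V^{-J}$.
\end{proof}

The second estimate is needed only in Section~\ref{sec:upper}.

\begin{prop}\label{prop:upper}
One can choose $K$ and $r_0$ so that, for $1/\log x\le r\le r_0$, all $j\ne j'$, all $v\in\RR$ and all local forms $U$,
\[
\E_T\Big[(1+|U|^4)\,\I_{\{|\Re(\ell_j-\ell_{j'})(s_0+\ii\tau)-v|\le1\}}\Big]\ll V^{-1/2}.
\]
\end{prop}

\begin{proof}
Take $d=1$, $\Theta(z)=\Re(z_j-z_{j'})$ and $\Lambda=\kappa=1$. Call block $k<m$ good if $\eta_k\le2^{-k}/20$, and block $m$ good if $\eta_m\le1/20$. Put $\omega_0=1$ and $\omega_h=2^h\eta_{h-1}$ for $1\le h\le m$.

Suppose that $|S-v|\le2$ and that block $m$ is good. Let $h$ be minimal such that blocks $h,\dots,m$ are good. Then $\omega_h\ge1/10$. There is an integer $u$ with $|S_h-v-u|\le1$, and it satisfies $|u|\le3+|S-S_h|$. Since $g\ge\frac34g(0)$ on $[-1,1]$, \eqref{eq:pointwise} gives $|Q_{h,v+u}|\ge g(0)/2$. Thus, in all cases,
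\[
\I_{\{|S-v|\le2\}}\ll\eta_m^2+\sum_{h=0}^m\sum_{u\in\ZZ}|Q_{h,v+u}|^2\,\frac{\omega_h^2(1+|S-S_h|^2)}{1+u^2}.
\]
Multiply by $1+|U|^4$ and apply \eqref{eq:MV} term by term, with $K$ large. The variable $\omega_h(1+|S-S_h|)$ depends only on the large primes. By \eqref{eq:eta}, its $L^8$ norm is $\ll(h+1)^22^he^{-2h}\ll2^{-h}$. By Lemma~\ref{lem:Q} and \eqref{eq:local}, the term $(h,u)$ contributes $O(4^{-h}(1+u^2)^{-1}V^{-1/2})$. The term $\eta_m^2$ contributes $O(r^2)$. Summing and using \eqref{eq:Sell} proves the claim.
\end{proof}

\section{Transfer of zeros}\label{sec:transfer}

In this section we use only that $F$ is a Dirichlet series, absolutely convergent for $\sigma>3/2$, with the continuation and growth described in (H2). We assume that $F$ is not identically zero, since otherwise \eqref{eq:main} is trivial.

\subsection{Some facts from function theory}

The first nonzero term of $F$ dominates when $\sigma$ is large. Hence there are $n_0\ge1$ and $\sigma_2\ge2$ such that $|F(s)|\asymp n_0^{-\sigma}$ and $F'/F\ll1$ for $\sigma\ge\sigma_2$.

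For large $|t|$, let $\mathcal Z_t$ be the multiset of zeros with $\beta\ge0$ and $|\gamma-t|\le2$. Apply Jensen's formula and Landau's lemma \cite[\S3.9]{Tit} on a disc of fixed large radius centered at $\sigma_2+\ii t$. They give $\#\mathcal Z_t\ll\log|t|$ and
\begin{equation}\label{eq:Landau}
\frac{F'}F(s)=\sum_{\rho\in\mathcal Z_t}\frac1{s-\rho}+O(\log|t|)\qquad(\tfrac12\le\Re s\le\sigma_2,\ |\Im s-t|\le1).
\end{equation}
For a set $\Gamma$ of $n$ real numbers, the integral of $\log^+(1/\operatorname{dist}(y,\Gamma))$ over a unit interval is $O(\log(2+n))$. Consequently, for all real $t$, and uniformly for $\frac12\le\sigma\le\frac34$,
\begin{equation}\label{eq:logder}
\int_t^{t+1}\log^+\Big|\frac{F'}F(\sigma+\ii y)\Big|\,\dd y\ll\log\log(10+|t|).
\end{equation}

Let $\sigma_1=\frac12+r$ with $0<r\le\frac14$. We call $r$ \emph{regular} if $|\beta-\sigma_1|(1+|\gamma|)^2$ is bounded away from zero over the zeros with $\beta\ge0$. By the Borel--Cantelli lemma, almost every $r$ is regular. This property will be used only qualitatively. Let $B$ be the Blaschke product of the half-plane $\sigma>\sigma_1$ defined by
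\[
|B(s)|=\prod_\rho\Big|\frac{s-\rho}{s-\rho^*}\Big|,\qquad\rho^*=2\sigma_1-\overline\rho,
\]
where $\rho$ runs over the zeros of $F$ with $\beta>\sigma_1$, together with the point $1$.

Finally, let $\Psi$ be holomorphic and polynomially bounded in $\sigma\ge\sigma_1$. Then $\log|\Psi|$ is at most the Poisson integral of its boundary values. If $z=\sigma_1+r+\ii t$, Harnack's inequality for the Poisson kernel gives
\begin{equation}\label{eq:Poisson}
\log|\Psi(s)|\le3\int\log^+|\Psi(\sigma_1+\ii t+\ii y)|\,\dd\varpi(y)\qquad(|s-z|\le r/2).
\end{equation}

\subsection{A substitute for Rouch\'e's theorem}

\begin{prop}\label{prop:transfer}
For all $K,R\ge1$ there is $A_0\ge1$ such that the following holds for large $T$. Let $r\in[A_0/\log T,\frac14]$ be regular, let $t\in[T,2T]$, and put $z=\frac12+2r+\ii t$. Let $f$ be an everywhere absolutely convergent Dirichlet series whose coefficients agree with those of $F$ for $n\le x=T^{1/K}$. Suppose that, for some $M>0$:
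\begin{itemize}
\item[(a)] $\displaystyle\int\log^+\frac{(|f|+r|f'|)(\sigma_1+\ii t+\ii y)}M\,\dd\varpi(y)\le R$;
\item[(b)] $f$ has a zero inside a circle $\mathcal C$ of center $z$ and radius at most $r/2$, and $|f|\ge M/R$ on $\mathcal C$.
\end{itemize}
Then $|B(z)|<9/10$.
\end{prop}

\begin{proof}
For $\rho\in\mathcal Z_t$, let $\tilde\rho$ be whichever of $\rho$ and $\rho^*$ lies to the left of the line $\sigma=\sigma_1$. Put
\[
H(s)=\log T+\sum_{\rho\in\mathcal Z_t}\frac1{s-\tilde\rho},\qquad
\Psi(s)=\Big(f(s)\frac{F'}F(s)-f'(s)\Big)\frac{B(s)\,x^{s-\sigma_1}}{M\,H(s)} .
\]
In the half-plane $\sigma\ge\sigma_1$ we have $\Re H\ge\log T$, and $B$ cancels the poles of $F'/F$. So $\Psi$ is holomorphic there.

It is also polynomially bounded. For $\sigma\le\sigma_2$ this follows from \eqref{eq:Landau}, the inequality $|B(s)/(s-\rho)|\le1/|\beta-\sigma_1|$, and the regularity of $r$. For $\sigma\ge\sigma_2$ it follows from
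\[
f\frac{F'}F-f'=(f-F)\frac{F'}F-(f-F)'=O_{f,x}(x^{-\sigma}).
\]

We now bound $\Psi$ on the boundary line. There $1/(s-\rho)$ and $1/(s-\rho^*)$ have equal imaginary parts and opposite real parts. Hence $|\sum_{\rho\in\mathcal Z_t}1/(s-\rho)|\le|H(s)|$, and \eqref{eq:Landau} gives $|F'/F|\ll|H|$ for $|\Im s-t|\le1$. On the whole line, since $r\log T\ge1$,
\[
|\Psi|\le\frac{|f|+r|f'|}M\,\max\Big(1,\frac{|F'/F|}{|H|}\Big).
\]
We apply \eqref{eq:Poisson}, using (a), and using \eqref{eq:logder} for the part $|y|>1$. This gives $\log|\Psi(s)|\le3R+O(1+r\log\log T)$ for $|s-z|\le r/2$. For large $T$ it follows that
\begin{equation}\label{eq:key}
|B(s)|\,\Big|f(s)\frac{F'}F(s)-f'(s)\Big|\ll_RM\,x^{-r/3}\,|H(s)|\qquad(|s-z|\le r/2).
\end{equation}

Suppose now that $|B(z)|\ge9/10$. The disc $|s-z|\le r/2$ lies within pseudo-hyperbolic distance $1/3$ of $z$. By the Schwarz--Pick lemma, $|B|\ge1/2$ on it. In particular $F$ has no zero there.

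Let $B_t$ be the part of $B$ coming from $\mathcal Z_t$. On the same disc $|B_t|\ge1/2$, and $|B_t'|\le2/r$ by Cauchy's inequality. Since
\[
H(s)=\log T+\sum_{\rho\in\mathcal Z_t}\frac1{s-\rho}-\frac{B_t'}{B_t}(s),
\]
we find that $|H|\le|F'/F|+O(\log T)$ on the disc. By (b) and \eqref{eq:key},
\[
\Big|\frac{F'}F-\frac{f'}f\Big|\ll_Rx^{-r/3}\Big(\Big|\frac{F'}F\Big|+\log T\Big)\qquad\text{on }\mathcal C .
\]
Also $|f'/f|\ll_R1/r\le\log T$ on $\mathcal C$, by (a), (b) and \eqref{eq:Poisson} applied to $rf'/M$. If $A_0$ is large, the term $|F'/F|$ on the right can be absorbed into the left side. With $A=r\log T\ge A_0$, we obtain
\[
r\,\Big|\frac{F'}F-\frac{f'}f\Big|\ll_RAe^{-A/(3K)}\qquad\text{on }\mathcal C.
\]
For large $A_0$ the left side is less than $1$. By the argument principle, $F$ and $f$ then have the same number of zeros inside $\mathcal C$. This contradicts (b).
\end{proof}

\begin{rem}
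The function $F-f$ itself cannot be treated in this way, since it might be as large as a power of $T$ on the line $\sigma=\sigma_1$. The logarithmic derivative is controlled there by $H$, wherever the zeros of $F$ may be.
\end{rem}

\section{The lower bound}\label{sec:lower}

We now combine Propositions~\ref{prop:lower} and~\ref{prop:transfer}.

\begin{thm}\label{thm:lower}
Let $L_1,\dots,L_J$ satisfy {\rm(H1)--(H3)}, let $P\in\CC[z_1,\dots,z_J]$ have at least two monomials, and let $F=P(L_1,\dots,L_J)$. There are $c,r_0>0$ such that, for all large $T$ and $1/\log T\le r\le r_0$,
\[
N_F(\tfrac12+r,T)\ge\frac{c\,T}{r\sqrt{\log(1/r)}} .
\]
In particular $N_F(\frac12,T)\gg T\log T/\sqrt{\log\log T}$.
\end{thm}

\subsection{Proof of the theorem}

The constants are chosen in the order $R$, $\varepsilon$, $K$, $A_0$, $r_0$, with $A_0\ge K$. Since $N_F(\sigma,T)$ decreases in $\sigma$, we may replace $r$ by a regular number in $[A_0r,2A_0r]$. We thus assume that $r$ is regular and $r\ge A_0/\log T$. Let
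\[
f(s)=P\big(e^{\ell_1(s)},\dots,e^{\ell_J(s)}\big).
\]
This Dirichlet series converges absolutely everywhere, and its coefficients agree with those of $F$ for $n\le x$.

\medskip
{\it Step 1: the target values.} Write $P=\sum_\alpha c_\alpha z^\alpha$. The convex hull of the exponents $\alpha$ has a one-dimensional face, which we call the edge. Let $\alpha_0$ be one of its endpoints, and let $\ee\in\ZZ^J$ be the primitive vector pointing along it from $\alpha_0$. Then
\begin{equation}\label{eq:edge}
f=e^{\alpha_0\cdot\ell}\Big(p(e^{\ee\cdot\ell})+\sum_{\alpha\text{ off the edge}}c_\alpha e^{(\alpha-\alpha_0)\cdot\ell}\Big),
\end{equation}
where $p$ is a nonconstant polynomial with $p(0)\ne0$. Choose $w_0\in\CC$ with $p(e^{w_0})=0$. Choose $u\in\RR^J$ with $\ee\cdot u=0$ and $(\alpha-\alpha_0)\cdot u\le-1$ for every exponent off the edge. Consider the points
\[
v=c_1\sqrt V\,u+(w_0+2\pi\ii k)\frac{\ee}{|\ee|^2}+y,\qquad|k|,|y|\le c_2\sqrt V,
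\]
where $k\in\ZZ$, and $y$ belongs to a fixed lattice of rank $2J-2$ in $\{y\in\CC^J:\ee\cdot y=0\}$. There are $\gg V^{J-1/2}$ such points, at mutual distances $\gg1$. If $c_1$ and then $c_2$ are small enough, they satisfy $|v|\le\sqrt V$ and
\begin{equation}\label{eq:targets}
\ee\cdot v\in w_0+2\pi\ii\ZZ,\qquad\Re\big((\alpha-\alpha_0)\cdot v\big)\le-\tfrac12c_1\sqrt V\quad\text{for $\alpha$ off the edge}.
\end{equation}

Let $\tau$ be uniform on $[5T/4,7T/4]$. For small $\varepsilon$, the events of Proposition~\ref{prop:lower} attached to these points are disjoint. Their union has probability $\gg V^{J-1/2}V^{-J}=V^{-1/2}$.

\medskip
{\it Step 2: a zero of $f$.} Suppose that $z=s_0+\ii\tau$ satisfies \eqref{eq:ev1} and \eqref{eq:ev2} for one of these points $v$. Put $M=|e^{\alpha_0\cdot v}|$. By \eqref{eq:targets}, $|e^{\alpha\cdot v}|\ll M$ for every exponent $\alpha$. Hence
\[
\log^+\frac{|f|+r|f'|}M\ll1+|\ell-v|+r|\ell'|,
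\]
and condition (a) of Proposition~\ref{prop:transfer} holds with a constant $O(R)$.

The function $\ell$ is the Poisson integral of its values on the line $\sigma=\sigma_1$. So \eqref{eq:ev2} gives $|\ell(s)-\ell(z)|\le3R$ for $|s-z|\le r/2$. The function $\varphi(\zeta)=\ee\cdot(\ell(z+r\zeta)-v)$ therefore satisfies
\[
\varphi(\zeta)=\varphi'(0)\zeta+O(\varepsilon+R|\zeta|^2)\quad(|\zeta|\le\tfrac14),\qquad\frac1R\le|\varphi'(0)|\ll R .
\]
Take $\varrho>0$ small in terms of $R$ and $P$, and set $\varepsilon=\varrho^2$. By Rouch\'e's theorem, $\varphi$ has a zero in $|\zeta|<\varrho$. Also $\varrho/(2R)\le|\varphi|\ll R\varrho$ on the circle $|\zeta|=\varrho$. Since $w_0$ is an isolated zero of $p(e^w)$, the function $p(e^{w_0+\varphi})$ has modulus at least a positive constant on this circle, and it vanishes inside.

The sum in \eqref{eq:edge} is $O_R(e^{-c_1\sqrt V/2})$ on the disc $|s-z|\le\varrho r$. If $r_0$ is small, a second use of Rouch\'e's theorem shows that $f$ has a zero in this disc, and that $|f|\gg M$ on its boundary. This is condition (b).

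\medskip
{\it Step 3: counting.} Proposition~\ref{prop:transfer} now gives $|B(s_0+\ii\tau)|<9/10$ with probability $\gg V^{-1/2}$. Thus
\begin{equation}\label{eq:count}
\int_{5T/4}^{7T/4}\log\frac1{|B(s_0+\ii t)|}\,\dd t\gg\frac T{\sqrt V}.
\end{equation}
The contribution of a point $\rho$ to the integrand is
\[
\frac12\log\Big(1+\frac{4r(\beta-\sigma_1)}{|s_0+\ii t-\rho|^2}\Big).
\]
Its integral over $t\in\RR$ is $2\pi\min(r,\beta-\sigma_1)\le2\pi r$. If $\gamma\notin[T,2T]$, the contribution is $O(r/|t-\gamma|^2)$ in the range of \eqref{eq:count}, and all these points together add $O(r\log T)$ to the integral. Therefore
\[
2\pi r\,N_F(\sigma_1,T)+O(r\log T)\gg T/\sqrt V,
\]
which proves the theorem. \qed

\subsection{Automorphic $L$-functions}\label{sec:automorphic}

\begin{cor}
Let $\pi_1,\dots,\pi_J$ be pairwise nonisomorphic unitary cuspidal automorphic representations of groups $GL(n_j)$ over $\mathbb Q$, with central characters trivial on the positive reals. Then Theorem~\ref{thm:lower} holds for $L_j(s)=L(s,\pi_j)$.
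\end{cor}

\begin{proof}
Conditions (H1) and (H2) are standard, with $\theta=\max_j(\frac12-\frac1{n_j^2+1})$; see \cite{RuSa}. The Rankin--Selberg function of $\pi_j\times\tilde\pi_{j'}$, with the ramified primes removed, has logarithm
\[
\sum_{p,a}a\,\lambda_j(p^a)\overline{\lambda_{j'}(p^a)}\,p^{-as},
\]
which converges absolutely for $\sigma>1$. At $s=1$ this function has a simple pole if $j=j'$, and is holomorphic and nonzero otherwise \cite{JS,Sha}. The ramified primes contribute $O(1)$ to the sums below, by (H1).

For a unit vector $z$, put $c(p^a)=a|z\cdot\lambda(p^a)|^2$, and $c(n)=0$ for other $n$. Then, for $1<\sigma\le3$,
\[
\sum_n\frac{c(n)}{n^\sigma}=\log\frac1{\sigma-1}+O(1),\qquad\sum_n\frac{c(n)\log n}{n^\sigma}\ll\frac1{\sigma-1}.
\]
Take $\sigma=1+1/\log y$. The second estimate shows that the first sum differs from $\sum_{n\le y}c(n)/n$ by $O(1)$. Hence $\sum_{n\le y}c(n)/n=\log\log y+O(1)$. By (H1), the powers with $a>a_0$ contribute $O(1)$. For the others, $c(n)/a_0\le|z\cdot\lambda(n)|^2\le c(n)$. This gives (H3).
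\end{proof}

\begin{rem}
Consider the Epstein zeta function of a positive definite binary form of fundamental discriminant and class number $h>1$. It is a multiple of $\sum_\chi\Re\chi(\mathfrak c)\,L(s,\chi)$, where $\mathfrak c$ is an ideal class and $\chi$ runs over the class group characters. Each $L(s,\chi)$ is cuspidal or a product of two Dirichlet $L$-functions. Since $\sum_{\chi\ne1}\chi(\mathfrak c)\ne0$, some nontrivial character occurs, and the corollary applies.

Conditions (H1)--(H3) also hold for the $L$-functions of all characters to a fixed modulus $q$. Theorem~\ref{thm:lower} therefore covers the Davenport--Heilbronn function, and the Hurwitz functions $\zeta(s,a/q)$ with $(a,q)=1$ and $q\ge3$.
\end{rem}

\section{The upper bound under the Riemann hypothesis}\label{sec:upper}

We return to the setting of Bombieri and Hejhal. Let $F=\sum_jb_jL_j$ with $J\ge2$ and nonzero real $b_j$. In addition to (H1)--(H3), assume that there are a factor $G(s)=q^s\prod_\nu\Gamma(\alpha_\nu s+\mu_\nu)$, with $q,\alpha_\nu>0$, and a number $\omega$ of modulus one, with the following properties. Each $L_j^*=GL_j$ is meromorphic of order one, has no poles other than $0$ and $1$, satisfies $L_j^*(s)=\omega\overline{L_j^*(1-\overline s)}$, and has all its zeros on the critical line.

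Call a zero of $L_j$ \emph{$a$-isolated} if it is simple and no other zero of $L_j$ lies within $2a/\log T$ of it. Let $\mathcal N(a,T)$ be the total number of zeros of $L_1,\dots,L_J$ with ordinate in $[T-1,2T+1]$ which are not $a$-isolated, counted with multiplicity.

\begin{thm}\label{thm:upper}
Under these assumptions, uniformly for $0<a\le1$,
\begin{align}
N_F\Big(\frac12+\frac a{\log T},T\Big)&\ll\log(2/a)\,\frac{T\log T}{\sqrt{\log\log T}},\label{eq:up1}\\
N_F(\tfrac12,T)&\ll\log(2/a)\,\frac{T\log T}{\sqrt{\log\log T}}+\mathcal N(a,T).\label{eq:up2}
\end{align}
\end{thm}

\begin{proof}
Fix $K$ and $r_0$ as in Proposition~\ref{prop:upper}, and let implied constants depend on them. Put $\delta=1/\log x=K/\log T$. All heights below are $\asymp T$, and $\tau$ is uniform on $[T/3,4T]$.

\medskip
{\it Step 1: Selberg's approximation.} Selberg's identity, proved as in \cite[\S14.20]{Tit}, reads
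\[
\frac{L_j'}{L_j}(s)=\ell_j'(s)+\delta\sum_\rho\frac{x^{\rho-s}-x^{2(\rho-s)}}{(s-\rho)^2}.
\]
Here $\rho$ runs over all zeros of $L_j$, a pole being counted negatively. Let $\Sigma(t)=\sum_\gamma\delta/(\delta^2+(t-\gamma)^2)$, the sum being over the zeros of $L_j^*$. For $\sigma\ge\frac12+\delta$ we get
\[
|L_j'/L_j(s)-\ell_j'(s)|\le x^{1/2-\sigma}\big(2\Sigma(t)+O(1)\big),
\]
where the $O(1)$ accounts for the pole and the trivial zeros. The Hadamard factorization gives $\Sigma(t)=\Re L_j'/L_j(\frac12+\delta+\ii t)+O(\log T)$. As $2/e<1$, it follows that $\Sigma(t)\ll\log T+|\ell_j'(\frac12+\delta+\ii t)|$. Integrating in $\sigma$,
\begin{equation}\label{eq:Sel1}
\log|L_j(s)|=\Re\ell_j(s)+O\big(1+\delta|\ell_j'(\tfrac12+\delta+\ii t)|\big)\qquad(\sigma\ge\tfrac12+\delta).
\end{equation}
The Hadamard factorization also gives $\Re L_j'/L_j\ge-O(\log T)$ for $\frac12<\sigma\le1$. Together with the functional equation, this shows that
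\begin{equation}\label{eq:Sel2}
\log|L_j(s)|\le\log|L_j(\tfrac12+22\delta+\ii t)|+O(1)\qquad(|\sigma-\tfrac12|\le22\delta).
\end{equation}

\medskip
{\it Step 2: ties are rare.} For $\delta\le r\le\sigma_2+1$, let $\cD_r(t)$ be the disc of center $\frac12+2r+\ii t$ and radius $r$. Let $\cD_*(t)$ be the disc of center $\frac12+2\delta+\ii t$ and radius $20\delta$; for this disc we set $r=\delta$. We write $\frac12\cD$ and $\frac14\cD$ for the concentric discs with the radius so reduced. For any of these discs $\cD$, with center $z$, put
\[
m_j=\Re\ell_j(z),\qquad\cM=1+\sum_j\frac1{|\cD|}\iint_\cD\big|\log|L_j|-m_j\big| .
\]
For $t=\tau$, the quantity $\cM$ is bounded by a constant times an average of $1+|U|$ over a deterministic family of local forms $U$. For $\cD_r$ this follows from \eqref{eq:Sel1}. For $\cD_*$, the function $u=\log|L_j|-m_j$ is subharmonic, so the mean of $|u|$ is at most twice the mean of $u^+$, minus $u(z)$. We bound these two terms by \eqref{eq:Sel1} and \eqref{eq:Sel2}.

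Let $C_1=C\log(2/a)$ with $C$ large. Call $\cD$ \emph{tied} if $|m_j-m_{j'}|\le C_1\cM$ for some $j\ne j'$. Then
\[
\cM\,\I_{\rm tied}\ll\sum_{j\ne j'}\sum_{v\in\ZZ}(1+|v|/C_1)^{-3}\,\cM^4\,\I_{\{|m_j-m_{j'}-v|\le1\}} .
\]
For $r\le r_0$, Jensen's inequality and Proposition~\ref{prop:upper} give
\begin{equation}\label{eq:tied}
\E_T[\cM\,\I_{\rm tied}]\ll\frac{C_1}{\sqrt{\log(2+1/r)}} .
\end{equation}
For $r>r_0$ the same bound holds, since $\E_T\cM\ll1$ by \eqref{eq:MV}.

\medskip
{\it Step 3: discs which are not tied.} Say that $L_j$ \emph{dominates} at $s$ if $|b_jL_j(s)|>2\sum_{j'\ne j}|b_{j'}L_{j'}(s)|$. On $\cD_r(t)$ the functions $\log|L_j|$ are harmonic, so they equal $m_j+O(\cM)$ on $\frac12\cD_r(t)$. If the disc is not tied, one $L_j$ dominates throughout $\frac12\cD_r(t)$.

Now consider $\cD_*(t)$. Testing the Laplacian of $\log|L_j|-m_j$ against a bump function shows that $L_j$ has $O(\cM)$ zeros in $\frac12\cD_*(t)$. Subtracting the corresponding terms $\log(|s-\rho|/\delta)$ leaves a harmonic function on $\frac12\cD_*(t)$ with mean modulus $O(\cM)$. Hence
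\[
\log|L_j(s)|=m_j-\sum_\rho\log^+\frac\delta{|s-\rho|}+O(\cM)\qquad\text{on }\tfrac14\cD_*(t).
\]
Suppose that $\cD_*(t)$ is not tied, and let $j$ maximize $m_j$. By averaging, there are $t_-\in[t-2\delta,t-\delta]$ and $t_+\in[t+\delta,t+2\delta]$ with $\sum_\rho\log^+(\delta/|t_\pm-\gamma|)\ll\cM$. Consider the rectangle
\[
\mathcal R(t)=\{s:|\Re s-\tfrac12|<2\delta,\ t_-<\Im s<t_+\}.
\]
Its closure lies in $\frac14\cD_*(t)$. If $C$ is large, $L_j$ dominates on its boundary, and at each of its points at distance at least $a/\log T$ from the zeros of $L_j$.

In particular $\mathcal R(t)$ contains no zero counted in \eqref{eq:up1}. By Rouch\'e's theorem, $F$ and $L_j$ have equally many zeros in $\mathcal R(t)$. If $\rho\in\mathcal R(t)$ is an $a$-isolated zero of $L_j$, then $F$ has exactly one zero in $\mathcal R(t)\cap\{|s-\rho|<a/\log T\}$. By symmetry, this zero is on the critical line. So the number of zeros of $F$ in $\mathcal R(t)$ off the line is at most the number of zeros of $L_j$ there which are not $a$-isolated.

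By \eqref{eq:tied}, there is a progression $t_0+\delta\ZZ$ such that the sum of $\cM$ over the tied discs $\cD_*(t)$, with $t\in(t_0+\delta\ZZ)\cap[T/3,4T]$, is $O(\mathcal B)$, where
\[
\mathcal B=C_1\frac{T\log T}{\sqrt{\log\log T}} .
\]
Let $\Omega$ be the union of the rectangles $\mathcal R(t)$ over the remaining points $t$ of this set. These rectangles have bounded overlap. To prove both \eqref{eq:up1} and \eqref{eq:up2}, it now suffices to show that $F$ has $O(\mathcal B)$ zeros outside $\Omega$ with $\beta>\frac12$ and $T\le\gamma\le2T$.

\medskip
{\it Step 4: the zeros outside $\Omega$.} In the region $\Im s>T/4$, consider the subharmonic function
\[
\Phi=\max\big(\log|F|,\ \log|b_1L_1/3|,\ \dots,\ \log|b_JL_J/3|\big)
\]
and the positive measure $\mu=\Delta\Phi$. Put $W=\Phi-\log|F|\ge0$. By the functional equation, $\mu$ and $W$ are symmetric about the critical line. Both vanish near any point where some $L_j$ dominates. Since $\Phi=\max_j\log|L_j|+O(1)$, testing against a bump function gives $\mu(\frac12\cD)\ll\cM$ for each of our discs.

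Let $\mathcal K=[-\sigma_2,\sigma_2+1]\times[T/2,3T]$. The part of $\mathcal K\setminus\Omega$ with $|\sigma-\frac12|<2\delta$ is covered by the discs $\frac12\cD_*(t)$ for which $t$ is in our progression and $\cD_*(t)$ is tied. It therefore has $\mu$-measure $O(\mathcal B)$. By symmetry, Step 3 and \eqref{eq:tied}, the part with $|\sigma-\frac12|\ge2\delta$ has $\mu$-measure
\[
\ll\int_\delta^{\sigma_2+1}\int_{T/3}^{4T}\mu\big(\tfrac12\cD_r(t)\big)\,\frac{\dd t\,\dd r}{r^2}\ll C_1T\int_\delta^{\sigma_2+1}\frac{\dd r}{r^2\sqrt{\log(2+1/r)}}\ll\mathcal B .
\]

Take fixed smooth functions $0\le\chi_1,\chi_2\le1$ such that $\chi(s)=\chi_1(\sigma)\chi_2(t/T)$ is supported in $\mathcal K$ and equals $1$ on $[1-\sigma_2,\sigma_2]\times[T,2T]$. As $W$ vanishes near $\partial\Omega$,
\[
2\pi\sum_{\rho\notin\Omega}\chi(\rho)=\int_{\CC\setminus\Omega}\chi\,\dd\mu-\iint_{\CC\setminus\Omega}W\Delta\chi,
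\]
where the sum is over the zeros of $F$. On the part of $\mathcal K$ where $\chi_1''\ne0$ we have $W\ll1$, by the choice of $\sigma_2$ and by symmetry. Also $\iint_{\mathcal K}W\ll T\log T$. This follows from polynomial growth and the mean value inequality for $\log|F|$ on discs centered on the line $\sigma=\sigma_2$. Thus $\iint W|\Delta\chi|\ll T$, and the sum over $\rho$ is $O(\mathcal B)$.
\end{proof}

\begin{rem}
Suppose that, for some constant $C>0$, the choice $a=(\log\log T)^{-C}$ gives $\mathcal N(a,T)\ll T\log T/\sqrt{\log\log T}$. (The random matrix prediction is $\mathcal N(a,T)\asymp a^3T\log T$.) Then Theorems~\ref{thm:lower} and~\ref{thm:upper} yield
\[
\frac{T\log T}{\sqrt{\log\log T}}\ll N_F(\tfrac12,T)\ll\frac{T\log T\,\log\log\log T}{\sqrt{\log\log T}} .
\]
\end{rem}

\end{document}
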